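# Static priorities in many-server queues with general service times: the cμ/θ rule, global convergence, and the Foss–Stolyar conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a multiclass many-server queue with abandonment, run under nonpreemptive static priority, converges to its fluid equilibrium at every load and for all class-dependent service densities with finite mean. This answers questions of Atar, Kang, Kaspi and Ramanan and establishes the asymptotic optimality of the $c\mu/\theta$ rule in this generality. The results extend to several server pools. The same argument proves the conjecture of Foss and Stolyar that Join-Idle-Queue has vanishing waiting probability for every service distribution and every load below 1.

## 1. Introduction

### Previous results

**Priority scheduling.** Atar, Giat and Shimkin [1] introduced the $c\mu/\theta$ rule and proved it asymptotically optimal for exponential service times. Fluid limits for general service times were obtained by Kang and Ramanan [8] for one class, and by Atar, Kaspi and Shimkin [3] under priority. Passing to steady state requires control of the long-time behaviour of the fluid equations. Atar, Kang, Kaspi and Ramanan [2] identified a gap at this point in [3] and [9], and repaired it in two cases, assuming a unique invariant state.

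- *One class.* At loads $\ge1$, they require the service hazard rate to be decreasing, or bounded away from $0$ and $\infty$. At load exactly 1, they obtain convergence of stationary distributions but not of the full fluid state.
- *Several classes.* They require exponential patience times and a single service distribution for all classes, with hazard rate bounded away from $0$ and $\infty$.

These conditions exclude lognormal, Erlang and uniform service times. Long and Zhang [12] treat one class when the renewal function is convex or concave; see [2, §1.1]. Their 2013 preprint claims more, but infers convergence of a function from convergence of its time averages.

The authors of [2] ask which service densities give convergence, what happens at critical load, and whether convergence and the optimality of the $c\mu/\theta$ rule hold for class-dependent service distributions. Related open problems on abandonment penalties are discussed in [14, 17].

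**Join-Idle-Queue (JIQ).** Stolyar [15] proved that the stationary waiting probability vanishes when the service hazard rate is decreasing. Foss and Stolyar [7] proved this for arbitrary distributions at loads below $1/2$, and conjectured it for all loads below 1. Liu, Gong and Ying [10] proved it for finite-phase Coxian distributions with finite buffers, in a heavy-traffic regime. They left arbitrary distributions open.

### New results

- Theorems 1 and 3 prove convergence to equilibrium, for the stochastic system and the fluid equations respectively. They allow all class-dependent service densities with finite mean, general patience distributions, and all loads.
- Theorem 2 proves the optimality of the $c\mu/\theta$ rule for all such densities. More generally, it gives an optimal static priority rule for any network of classes and pools.
- Theorem 4 proves the Foss–Stolyar conjecture.

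### Method

We use the approach of Aveklouris, DeValve, Stock and Ward [4] to matching impatient demand and supply. They show that constant matching rates determine the queues through a monotone scalar equation. They also show that an extreme-point rate vector is attained by a priority list obtained by peeling leaves from a forest. As they point out, their convergence proof benefits from service being instantaneous.

We regard a service start as a match between a customer and a server, and peel the same forest. At a leaf edge, let $u$ be the shortfall of the matching rate below its target, and let $G$ be the service distribution. The additional observation is that
$$u\le G*u,$$
whatever the lower-priority classes do. The Choquet–Deny theorem and the capacity constraint then force $u=0$. So the matching rates are constant, and the scalar equation applies.

Leaf priorities were studied for exponential service without abandonment by Stolyar and Yudovina [16]. The potential queue is from [8], and the scalar function $m_j$ below also appears in Zhang [18]. The functional in Lemma 6 is a one-sided relative of the entropies in [2, 13].

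## 2. Model and results

Write $\bar G=1-G$. There are finitely many customer classes $j$, server pools $p$, and permitted *activities* $e=(j,p)$. We write $e\ni j$ and $e\ni p$ for incidence. In system $n$, pool $p$ has $n\beta_p+o(n)$ servers, where $\beta_p>0$.

Service is nonpreemptive. Successive service times on $e$ are i.i.d. with distribution $G_e$, density $g_e$, and finite mean $s_e=1/\mu_e$. Class-$j$ patience times are i.i.d., with a continuous distribution $F_j$ on $(0,\infty)$ of finite mean. A customer who is still waiting at its *deadline* (arrival time plus patience) abandons. These sequences are independent of each other, and jointly independent of the arrivals and the initial state.

The arrival counts satisfy, for some $\lambda_j>0$ and every $h>0$,
$$\sup_{t\ge0}E\big|A_j^n(t,t+h]/n-\lambda_jh\big|\to0. \tag{A}$$
This holds for renewal processes of rate $\lambda_j$ sped up by $n$.

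Let $Z^n(t)$ count the initial customers whose residual time at time 0 exceeds $t$. Here residual time means residual service for customers in service and residual patience for those waiting. Assume
$$\sup_n EZ^n(0)/n<\infty,\qquad \lim_{t\to\infty}\limsup_n EZ^n(t)/n=0. \tag{I}$$
This holds for an empty start. It also holds in a stationary regime, where Campbell's formula bounds $EZ^n(t)$ by $O(n)\int_t^\infty(\sum_j\bar F_j+\sum_e\bar G_e)$.

Let $Q_j^n$, $B_e^n$ and $I_p^n$ count waiting customers, services in progress, and idle servers. Let $K_e^n$, $D_e^n$ and $R_j^n$ be the counting measures of starts, completions, and abandonments.

**Priority policies.** An ordered list of some of the activities defines a policy. An arrival uses the first listed activity of its class that has an idle server, and otherwise waits. A freed server uses the first listed activity of its pool that has a waiting customer, and otherwise idles. Each class is served in order of arrival. At time 0 all possible starts are made in list order. Simultaneous events are processed one at a time, abandonments first.

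The list is a **leaf order** if each listed activity has an endpoint that belongs to no later activity. With one pool, every list is a leaf order.

For listed $e=(j,p)$, define recursively
$$a_e=\lambda_j-\sum_{e'<e,\ e'\ni j}x_{e'},\qquad b_e=\beta_p-\sum_{e'<e,\ e'\ni p}s_{e'}x_{e'},\qquad x_e=\min(a_e,b_e/s_e).$$
Put $y_j=\sum_{e\ni j}x_e$, and define $\phi_j$ and $m_j$ by
$$\phi_j(w)=\lambda_j\int_0^w\bar F_j,\qquad m_j(\phi_j(w))=\lambda_j\bar F_j(w)\qquad(0\le w\le\infty).$$
The function $m_j$ is continuous and nonincreasing on $[0,\phi_j(\infty)]$, going from $\lambda_j$ to 0.

Let $\mathcal Q_j=\{0\}$ if $s_ex_e<b_e$ for some listed $e\ni j$. Otherwise let $\mathcal Q_j=\{q:m_j(q)=y_j\}$. If $F_j$ is strictly increasing until it reaches 1, then $\mathcal Q_j$ is the single point $\phi_j(F_j^{-1}(1-y_j/\lambda_j))$, which is the invariant queue length of [4].

**Theorem 1.** *Under any leaf order, for every sequence $t_n\to\infty$ and every $h>0$, the following limits hold in $L^1$:*
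$$\frac{K_e^n(t_n,t_n+h]}n\to x_eh,\qquad \frac{B_e^n(t_n)}n\to s_ex_e,\qquad \operatorname{dist}\Big(\frac{Q_j^n(t_n)}n,\mathcal Q_j\Big)\to0.$$
*The counting measure of the ages of services on $e$ at time $t_n$, divided by $n$, converges weakly in probability to $x_e\bar G_e(a)\,da$. In particular, these limits hold for stationary distributions.*

Given penalties $\gamma_j\ge0$, define the cost $J^n(T)=(nT)^{-1}\sum_j\gamma_jER_j^n[0,T]$. Using all permitted activities, set
$$V^*=\min\Big\{\sum_j\gamma_j\Big(\lambda_j-\sum_{e\ni j}z_e\Big):\ z\ge0,\ \sum_{e\ni j}z_e\le\lambda_j,\ \sum_{e\ni p}s_ez_e\le\beta_p\Big\}. \tag{1}$$
A nonpreemptive policy is *admissible* if it does not see service times before they start or deadlines before they occur. It may idle servers and serve customers out of order.

**Theorem 2.** *Every sequence of admissible policies satisfies $\liminf_{n,T\to\infty}J^n(T)\ge V^*$. Some leaf order attains $\lim_{n,T\to\infty}J^n(T)=V^*$. With one pool, one may order the classes by decreasing $\gamma_j\mu_j$.*

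Suppose patience times, including the initial residual ones, are exponential with rates $\theta_j$. Then $ER_j^n[0,T]=\theta_jE\int_0^TQ_j^n$. Taking $\gamma_j=c_j/\theta_j$ shows that **the $c\mu/\theta$ rule is asymptotically optimal for holding costs $c_j$, for arbitrary class-dependent service densities with finite mean.**

Next consider the fluid equations of [2, 3, 8], in integrated form. There is one pool, with $\beta=1$. Classes $1,2,\dots$ are in priority order, and each $F_j$ has a density $f_j$. The functions $K_j$ are nondecreasing and right-continuous, with $K_j(0)=0$. The finite age measures $\nu_{j,t}$ satisfy, for bounded measurable $\psi$,
$$\int\psi\,d\nu_{j,t}=\int\psi(a+t)\frac{\bar G_j(a+t)}{\bar G_j(a)}\,\nu_{j,0}(da)+\int_0^t\psi(t-v)\bar G_j(t-v)\,dK_j(v). \tag{2}$$
The finite potential-queue measures $\eta_{j,t}$ satisfy (2) with $F_j$ and $\lambda_j\,dv$ in place of $G_j$ and $dK_j$. Writing $B_j(t)=|\nu_{j,t}|$ for total mass,
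$$0\le Q_j(t)=Q_j(0)+\lambda_jt-K_j(t)-\int_0^tr_j\le|\eta_{j,t}|,\qquad \sum_jB_j=\min\Big\{1,\sum_j(B_j+Q_j)\Big\}. \tag{3}$$
Here $r_j(t)$ is the integral of $f_j/\bar F_j$ over the youngest $Q_j(t)$ units of mass of $\eta_{j,t}$. Finally, $dK_j$ does not charge $\{Q_i>0\}$ for $i<j$.

**Theorem 3.** *For every solution, as $t\to\infty$, we have $\operatorname{dist}(Q_j(t),\mathcal Q_j)\to0$, and in total variation*
$$\nu_{j,t}\to x_j\bar G_j(a)\,da,\qquad \eta_{j,t}\to\lambda_j\bar F_j(a)\,da.$$

Every choice of $q_j\in\mathcal Q_j$, together with these measures, is an invariant state. So a unique invariant state is always globally attracting. Some condition on the service distribution is needed, since deterministic service produces periodic solutions [11].

The last result concerns $n$ identical servers with separate infinite buffers and no abandonment. Arrivals are Poisson with rate $n\lambda$. JIQ sends an arrival to an idle server if there is one, and otherwise to a uniformly chosen server. Each server uses a work-conserving discipline. Let $X^n(w)$ be the stationary fraction of servers whose workload exceeds $w$.

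**Theorem 4.** *Let $G$ be any service distribution with mean 1, and let $\lambda<1$. Under JIQ, the stationary probability that an arrival finds no idle server tends to 0, and*
$$\sup_{w\ge0}\Big|X^n(w)-\lambda\int_w^\infty\bar G\Big|\to0\quad\text{in probability}.$$

No density is assumed here. The proof also covers any stationary system of FIFO servers whose routing uses an idle server whenever possible and does not see the sizes of unstarted jobs. Join-the-shortest-queue is an example.

## 3. Entire fluid paths are constant

In convolutions, densities and tails are set to zero on $(-\infty,0)$. Put $\|k\|=\sup_t\int_t^{t+1}|k|$. Call $k$ *uniformly locally integrable* (ULI) if its translates are uniformly integrable on $[0,1]$. In the next two lemmas, $G$ has density $g$ and finite mean $s$.

**Lemma 5.** *If $\|k\|<\infty$, then $g*k$ is ULI. If $\sup_l\|k_l\|<\infty$ and $k_l\to k$ weakly in $L^1_{\rm loc}$, then $g*k_l\to g*k$ in $L^1_{\rm loc}$, and $\bar G*k_l\to\bar G*k$ pointwise.*

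*Proof.* For a bounded kernel with compact support, the convolutions are uniformly bounded and converge pointwise. Approximate $g$ in $L^1$ by such kernels, using $\|g*k\|\le\|g\|_{L^1}\|k\|$. Truncating $\bar G$ at an integer $M$ changes $\bar G*k_l$ by at most $\|k_l\|\sum_{i\ge M}\bar G(i)$. ∎

The **Choquet–Deny theorem** [5] states that if $G$ is a probability measure on $\mathbb R$ and $v=G*v$ is bounded and continuous, then every point of the support of $G$ is a period of $v$. By mollification, the almost-everywhere version holds for bounded measurable $v$.

**Lemma 6.** *Let $u$ be bounded and measurable on $\mathbb R$, with $0\le u\le g*u$ a.e. Then either $u=0$ a.e., or there is $c>0$ such that $u(t+\cdot)\to c$ in $L^1_{\rm loc}$ as $t\to-\infty$.*

*Proof.* The function $L=\bar G*u$ is bounded, nonnegative and locally absolutely continuous, with $L'=u-g*u\le0$. So $g*u-u\in L^1(\mathbb R)$, and $c=L(-\infty)/s$ exists. If $c=0$, then $L\equiv0$ and $u=0$ a.e.

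Suppose $c>0$. Since $g*u$ is bounded and uniformly continuous, every sequence $t_l\to-\infty$ has a subsequence along which $(g*u)(t_l+\cdot)$ converges locally uniformly to some $v$. Because $g*u-u\in L^1$, also $u(t_l+\cdot)\to v$ in $L^1_{\rm loc}$. Hence $v=g*v$, and $v$ is constant by Choquet–Deny. Finally $sv=\lim L(t_l)=sc$. ∎

Fix a leaf order. In this section and the next, all activities are listed ones. An **entire path** consists of functions on $\mathbb R$ with the following properties.

- **(E1)** Each $k_e\ge0$ is locally integrable, $B_e=\bar G_e*k_e$, and $I_p=\beta_p-\sum_{e\ni p}B_e\ge0$.
- **(E2)** Each $Q_j$ is locally absolutely continuous with values in $[0,\phi_j(\infty)]$, and $Q_j'=m_j(Q_j)-\sum_{e\ni j}k_e$ a.e.
- **(E3)** For each $e=(j,p)$, we have $Q_jI_p=0$. Later activities at $p$ have rate zero a.e. on $\{Q_j>0\}$. Later activities at $j$ have rate zero a.e. on $\{I_p>0\}$.

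**Proposition 7.** *On every entire path, $k_e=x_e$ a.e., and $Q_j$ is a constant in $\mathcal Q_j$.*

*Proof.* By (E2), $\|k_e\|<\infty$. Put $d_e=g_e*k_e$, so that $B_e'=k_e-d_e$. An absolutely continuous function has derivative zero a.e. on its zero set. Therefore
$$\sum_{e\ni j}k_e=\lambda_j\ \text{ a.e. on }\{Q_j=0\},\qquad \sum_{e\ni p}k_e=\sum_{e\ni p}d_e\ \text{ a.e. on }\{I_p=0\}. \tag{4}$$
Since $Q_jI_p=0$, we get $k_e\le\lambda_j+\sum_{e'}d_{e'}$. By Lemma 5, each $k_e$ is ULI.

We use induction along the list. Fix $e=(j,p)$ and drop its subscript. Each earlier activity has $k_{e'}=d_{e'}=x_{e'}$ and $B_{e'}=s_{e'}x_{e'}$. Let $\mathcal L$ be the set of later activities at $p$. Then
$$B+\sum_{e'\in\mathcal L}B_{e'}+I_p=b. \tag{5}$$

*Step 1: the leaf property.* We claim that
$$\text{a.e. on }\{k<a\},\quad I_p=0\ \text{ and }\ k_{e'}=0\text{ for all }e'\in\mathcal L. \tag{6}$$
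If $j$ has no later activity, then (4) gives $k=a$ a.e. on $\{Q_j=0\}$. So $Q_j>0$ a.e. on $\{k<a\}$, and (E3) gives (6).

Otherwise $\mathcal L=\emptyset$. Almost everywhere on $\{I_p>0\}$, we have $Q_j=0$ and the later activities at $j$ have rate zero, so $k=a$ by (4). Again (6) follows.

By (4) and (6), $k=d+\sum_{\mathcal L}d_{e'}\ge g*k$ a.e. on $\{k<a\}$. Since $x\le a$, the shortfall $u=(x-k)^+$ satisfies
$$u\le(x-g*k)^+\le g*u\quad\text{a.e.}$$

*Step 2: there is no shortfall.* Suppose $u$ is not a.e. zero, and take $c>0$ from Lemma 6. The measure of $\{u=0\}\cap[t-1,t]$ then tends to 0 as $t\to-\infty$. On $\{u>0\}$ we have $k=x-u<a$, so (6) applies there. Since all rates are ULI, as $t\to-\infty$,
$$k(t+\cdot)\to x-c,\qquad k_{e'}(t+\cdot)\to0\quad(e'\in\mathcal L)$$
in $L^1_{\rm loc}$. Lemma 5 and (5) give $I_p(t)\to b-s(x-c)\ge sc>0$. This contradicts $I_p=0$ a.e. on $\{u>0\}$. Hence $k\ge x$ a.e.

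*Step 3: there is no excess.* If $sx=b$, then $0\le\bar G*(k-x)=B-b\le0$, so $k=x$ a.e.

If $sx<b$, then $x=a$, and (E2) gives
$$Q_j'\le a-k\le0. \tag{7}$$
Since $Q_j$ is bounded, $k-a\in L^1(\mathbb R)$. Thus $B(-\infty)=sa<b$.

Suppose $Q_j(t_0)>0$ for some $t_0$. Then $Q_j>0$ on $(-\infty,t_0]$. On that half-line, (E3) gives $I_p=0$ and $B_{e'}=0$ for $e'\in\mathcal L$. So $B=b$ there by (5), a contradiction. Hence $Q_j\equiv0$, and (7) gives $k=a=x$ a.e. This completes the induction.

*Step 4: the queues.* Now $Q_j'=m_j(Q_j)-y_j$, the scalar equation of [4]. If the right side were nonzero at some time, then by monotonicity of $m_j$ it would keep its sign and have at least that magnitude at all earlier times. This would make $Q_j$ unbounded. So $Q_j$ is constant and $m_j(Q_j)=y_j$. Together with Step 3, this gives $Q_j\in\mathcal Q_j$. ∎

## 4. Proof of Theorem 1

### A sampling estimate

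Let $\tau_1\le\tau_2\le\cdots$ have counting measure $K$. Suppose each mark $S_i$ has distribution $G$ and is independent of $(\tau_1,S_1,\dots,S_{i-1},\tau_i)$. For a Borel set $\Gamma$, put $\chi(v)=G\{a:(v,a)\in\Gamma\}$. Orthogonality of martingale differences gives
$$E\Big(\sum_i1_\Gamma(\tau_i,S_i)-\int\chi\,dK\Big)^2\le E\int\chi\,dK. \tag{8}$$
We apply this to arrivals marked by patience times and to starts marked by service times. In every application the right side is $O(n)$, because the marks have finite mean and expected counts in unit intervals are $O(n)$.

### Compactness

Call a customer *potential* from its arrival until its deadline, whether or not it has been served. Initially waiting customers count as arriving at time 0. For $-\infty\le v\le t$, let $P_j^n(v,t)$ count the class-$j$ customers who are potential at $t$ and arrived after $v$. Under any policy,
$$Q_j^n(t)\le P_j^n(-\infty,t),\qquad K_e^n(t,t+h]\le Q_j^n(t)+A_j^n(t,t+h]\quad(e\ni j), \tag{9}$$
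and $K_e^n\{0\}\le Z^n(0)$. By (A) and (I), for large $n$ and all $t$,
$$EQ_j^n(t)+EK_e^n[t,t+1]\le Cn. \tag{10}$$

A hat denotes a process shifted by $t_n$ and divided by $n$. By (I), the initial residual times contribute $o(1)$ in $L^1$. So (8) gives, in $L^1$,
$$\hat P_j^n(v,t)\to\phi_j(t-v), \tag{11}$$
$$\hat B_e^n(t)-\int_{(-\infty,t]}\bar G_e(t-v)\,\hat K_e^n(dv)\to0, \tag{12}$$
$$\hat D_e^n(t,t']-\int\big[G_e(t'-v)-G_e(t-v)\big]\,\hat K_e^n(dv)\to0. \tag{13}$$
For (11) we also use (A), approximating the monotone integrable function $\bar F_j$ by step functions.

By (10), the random measures $\hat K_e^n$ are tight in the vague topology on $\mathbb R$. Given any subsequence, pass to a further one and use Skorokhod's representation, so that $\hat K_e^n\to K_e$ almost surely. By (10), the contributions of $v<-M$ to (12) and (13) are small in expectation for large $M$, uniformly in $n$.

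The integrand in (13) is continuous, so $\hat D_e^n(t,t']\to\int_t^{t'}g_e*K_e$ in probability. Each start after the initial instant is triggered by an arrival or a completion. Hence
$$K_e(dt)\le\Big(\sum_j\lambda_j+\sum_{e'}g_{e'}*K_{e'}(t)\Big)dt,$$
so $K_e$ has a density $k_e$. Then (12) gives $\hat B_e^n(t)\to\bar G_e*k_e(t)$ in probability.

Pass to a further subsequence along which these limits, (11), and the arrival limits hold almost surely at all rational arguments and at $v=-\infty$. Fix such an outcome. The processes are differences of monotone counts with continuous limits, so the convergence is locally uniform. This proves (E1).

By (11), the scaled number of class-$j$ deadlines in $(t,t']$ tends to $\lambda_j(t'-t)$. This number dominates $\hat R_j^n(t,t']$. So every subsequence has a further one along which $\hat Q_j^n$ and the increments of $\hat R_j^n$ converge locally uniformly. In the limit, $R_j$ is Lipschitz, and
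$$0\le R_j'\le\lambda_j,\qquad 0\le Q_j\le\phi_j(\infty),\qquad Q_j'=\lambda_j-R_j'-\sum_{e\ni j}k_e.$$

### The abandonment rate

Drop the index $j$ and fix a time $t$ at which $R'$ exists. Because a class is served in order of arrival, its waiting customers are its youngest potential customers.

Let $N^n$ be the scaled number of customers who arrive after $t-w$ and have their deadline in $(t,t+h]$. By (11),
$$N^n=\hat P^n(t-w,t)+\hat A^n(t,t+h]-\hat P^n(t-w,t+h)\to\lambda\int_w^{w+h}F.$$

If $\phi(w)>Q(t)$, then for large $n$ everyone waiting at $t$ arrived after $t-w$. So $\hat R^n(t,t+h]\le N^n$, and therefore $R'(t)\le\lambda F(w)$.

If $\phi(w)<Q(t)$, take $h$ so small that $\phi(w)+\lambda h<\min_{[t,t+h]}Q$. For large $n$, throughout $[t,t+h]$, every potential customer who arrived after $t-w$ is waiting. So $\hat R^n(t,t+h]\ge N^n$, and therefore $R'(t)\ge\lambda F(w)$.

These bounds, with $0\le R'\le\lambda$ and the continuity of $F$, give $R'=\lambda-m(Q)$. This proves (E2).

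### Priorities and conclusion

For listed $e=(j,p)$, the policy maintains $Q_j^nI_p^n=0$. Suppose $Q_j>0$ on a compact interval. For large $n$, queue $j$ is nonempty throughout that interval. This holds even between simultaneous events, since only $o(n)$ events occur at any instant. So no later activity at $p$ starts there. Similarly, if $I_p>0$ on a compact interval, every class-$j$ arrival there uses $e$ or an earlier activity. This proves (E3).

Every subsequential limit is therefore an entire path, and Proposition 7 gives the three limits in probability. Uniform integrability follows from (9), (11), (A), and the boundedness of $\hat B_e^n$. For the age measure, apply (12) with only the starts in $[t-a,t]$ counted. ∎

## 5. Proof of Theorem 2

**Lower bound.** Put $z_e^{n,T}=EK_e^n[0,T]/(nT)$. Flow balance, (A) and (10) give
$$\frac{ER_j^n[0,T]}{nT}=\lambda_j-\sum_{e\ni j}z_e^{n,T}+o(1)\qquad(n,T\to\infty). \tag{14}$$
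So every limit point $z$ satisfies the class constraints in (1).

Truncate service times at $M$. The truncated times of the services that one server starts in $[0,T]$ sum to at most $T+M$. Wald's identity gives $\sum_{e\ni p}z_e\int_0^M\bar G_e\le\beta_p$. Letting $M\to\infty$ shows that $z$ is feasible, and (14) gives the lower bound.

**An optimal leaf order.** Among the optimal solutions of (1), choose a vertex $z^*$ that minimizes $\sum_es_ez_e$.

The support of $z^*$ has no cycle. Suppose it had one, with $2l$ edges. By counting equations, some nonzero perturbation on these edges preserves all $l$ class totals and $l-1$ of the pool loads. If it changes the last pool load, choose its sign to reduce that load. This preserves optimality and contradicts minimality. If it does not, both signs are feasible, and $z^*$ is not a vertex.

Each tree of the support has at most one node with a slack constraint. Otherwise a tree with $l$ edges would have at most $l-1$ tight constraints, and there would again be a two-sided perturbation.

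Now peel leaves as in [4]. Root each tree at its slack node, or anywhere if it has none. Repeatedly delete a non-root leaf and append its edge to the list. This gives a leaf order.

Suppose $x_{e'}=z_{e'}^*$ for all $e'<e$. Feasibility gives $z_e^*\le\min(a_e,b_e/s_e)$. Equality holds because the deleted leaf is tight and has no later edge. Hence $x=z^*$ on the support. Theorem 1 and (10) give $z_e^{n,T}\to x_e$, so $J^n(T)\to V^*$ by (14).

With one pool, (1) is a fractional knapsack problem, solved greedily in decreasing order of $\gamma_j/s_j$. ∎

## 6. Proof of Theorem 3

The limit of $\eta_{j,t}$ follows from (2) by dominated convergence. Also $Q_j$ is bounded, and $Q_j(t)\le\phi_j(t)+o(1)$.

**Regularity.** By (2), $K_j-B_j$ is locally absolutely continuous, with derivative
$$d_j=d_j^0+g_j*dK_j,\qquad d_j^0(t)=\int\frac{g_j(a+t)}{\bar G_j(a)}\,\nu_{j,0}(da),\qquad d_j^0\in L^1(0,\infty).$$
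By (3), $B_j+Q_j$ is locally absolutely continuous. So is $\sum_jB_j$, and hence so is $\sum_jK_j$. Thus each $K_j$ has a density $k_j$, and $\|k_j\|<\infty$ by (3). Almost everywhere,
$$k_j=\lambda_j\ \text{ on }\{Q_j=0\},\qquad k_j=\sum_id_i-\sum_{i<j}k_i\ \text{ on }\{Q_j>0\}. \tag{15}$$
By Lemma 5, each $k_j$ is ULI.

On $[0,t)$, the measure $\eta_{j,t}$ has density $\lambda_j\bar F_j$ and mass $\phi_j(t)$. Hence
$$r_j(t)=\lambda_j-m_j\big(Q_j(t)\wedge\phi_j(t)\big)+\varepsilon_j(t),\qquad 0\le\varepsilon_j(t)\le\int\frac{f_j(a+t)}{\bar F_j(a)}\,\eta_{j,0}(da).$$
In particular, $\varepsilon_j\in L^1(0,\infty)$.

**Weak convergence.** Let $t_l\to\infty$. By the Dunford–Pettis and Arzelà–Ascoli theorems, along a subsequence $k_j(t_l+\cdot)$ converges weakly in $L^1_{\rm loc}(\mathbb R)$ and $Q_j(t_l+\cdot)$ converges locally uniformly. The limit satisfies (E1) by Lemma 5, (E2) by the formula for $r_j$, and (E3) by (3) and the priority condition.

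Proposition 7 now shows that $\operatorname{dist}(Q_j(t),\mathcal Q_j)\to0$ and that $k_j(t+\cdot)\to x_j$ weakly. By Lemma 5, $d_j(t+\cdot)\to x_j$ in $L^1_{\rm loc}$.

**Strong convergence.** Since $x_j\le\lambda_j$, (15) gives
$$(x_j-k_j)^+\le|x_j-d_j|+\sum_{i<j}|d_i-k_i|.$$
Also $|k_j-x_j|=(k_j-x_j)+2(x_j-k_j)^+$. Induction on $j$ therefore gives $k_j(t+\cdot)\to x_j$ in $L^1_{\rm loc}$. By (2), the total variation distance from $\nu_{j,t}$ to its claimed limit is at most
$$o(1)+\int_0^t\bar G_j(a)\,|k_j(t-a)-x_j|\,da.$$
This tends to 0 by Lemma 5. ∎

## 7. Proof of Theorem 4

Workloads under JIQ do not depend on the service discipline, so take it to be FIFO. By discarding jobs of size zero and rescaling time, assume $G(0)=0$. The system is stable [7, §2]. Take a stationary version on $\mathbb R$.

Routing does not see job sizes, so each size may be drawn when its service starts. Hats now denote division by $n$. The scaled measure of starts $\hat K^n$ has intensity $\lambda$.

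Let $Y^n(t,w)$ be the fraction of servers whose current job at time $t$ has residual size greater than $w$. Thus $\hat B^n(t)=Y^n(t,0)$ is the busy fraction. Apply (8) to the starts after time $-M$ and let $M\to\infty$. This gives
$$Y^n(t,w)-\int_{(-\infty,t]}\bar G(t+w-v)\,\hat K^n(dv)\to0\quad\text{in }L^1. \tag{16}$$

The measures $\hat K^n$ are tight. Let $K$ be a subsequential limit, realized almost surely. It is stationary, with intensity at most $\lambda$, so it almost surely gives no mass to any fixed countable set. The tails of the integrals in (16) are uniformly small in expectation. Hence, for each $t$,
$$\hat B^n(t)\to B(t):=\int_{(-\infty,t]}\bar G(t-v)\,K(dv)\quad\text{in probability}.$$
Almost surely, $B$ is right-continuous and locally of bounded variation, $dB=K-G*K$, and $B\le1$.

We claim that $K(dt)=\lambda\,dt$ almost surely.

**The shortfall inequality.** Let $k(t)=\liminf_{l\to\infty}lK(t,t+1/l]$, with $l$ an integer. This is a stationary measurable version of the density of the absolutely continuous part of $K$. Put $u=(\lambda-k)^+$.

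If $\hat B^n(t)+\hat A^n(t,t+h]\le1$, every arrival in $(t,t+h]$ starts at once. So almost surely, for all rational $t$ and $h>0$,
$$B(t)+\lambda h<1\quad\Longrightarrow\quad K(t,t+h]\ge\lambda h.$$
By right-continuity this extends to all real $t$. Thus $u(t)>0$ implies $B(t)=1$.

At almost every $t$ with $B(t)=1$, the function $B$ is differentiable and maximal, so $B'(t)=0$. Therefore $k=(G*K)'\ge G*k$ a.e. on $\{B=1\}$, where the inequality uses $K(dt)\ge k(t)\,dt$. It follows that $u\le G*u$ a.e. By stationarity, both sides have the same expectation. Hence, almost surely,
$$u=G*u\quad\text{a.e.}$$

**A shortfall forces full throughput.** By the ergodic theorem, $\kappa=\lim_{T\to\infty}K(0,T]/T$ exists almost surely, and $E\kappa\le\lambda$. Also $\sup_tK(t,t+1]<\infty$, because $B\le1$. Consider a path on which $u$ is not a.e. zero.

If $G$ is nonlattice, Choquet–Deny makes $u$ a positive constant a.e. Then $B=1$ a.e., and dominated convergence gives
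$$1=\frac1T\int_0^TB=\int_0^\infty\bar G(a)\frac{K(-a,T-a]}T\,da\to\kappa.$$

If $G$ is lattice, let $\delta\mathbb Z$ be the group generated by its support. Then $u$ is a.e. $\delta$-periodic. So there is $t$ with $B(t+l\delta)=1$ for all integers $l$. Since $\bar G$ is constant on each interval $[i\delta,(i+1)\delta)$,
$$1=\frac1L\sum_{l=1}^LB(t+l\delta)=\sum_{i\ge0}\bar G(i\delta)\frac{K(t-i\delta,\,t+(L-i)\delta]}L\to\kappa\,\delta\sum_{i\ge0}\bar G(i\delta)=\kappa.$$

So almost surely either $\kappa=1$ or $K(dt)\ge\lambda\,dt$. In both cases $\kappa\ge\lambda$. Since $E\kappa\le\lambda<1$, the first case has probability zero. The intensity bound now forces $K(dt)=\lambda\,dt$, proving the claim.

**Conclusion.** By (16), $Y^n(0,w)\to\lambda\int_w^\infty\bar G$ in probability. In particular, $\hat B^n(0)\to\lambda<1$. Poisson arrivals see time averages, so the waiting probability $\pi_n$ tends to 0.

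Mark a job if its completion leaves its server nonempty. Marked jobs correspond one-to-one to jobs that wait, so their starts have intensity $n\lambda\pi_n$. Every server with a waiting job is serving a marked job. Splitting according to whether that job started after time $-M$, we obtain
$$E\sup_w|X^n(w)-Y^n(0,w)|\le\lambda\pi_nM+\lambda\int_M^\infty\bar G.$$
Let $n\to\infty$ and then $M\to\infty$. This proves convergence of $X^n(w)$ for each $w$. It is uniform in $w$ because $X^n$ is monotone and the limit is continuous and vanishes at infinity. ∎

## References

Standard facts on tightness, Campbell's formula and the ergodic theorem for random measures can be found in [6].

1. R. Atar, C. Giat, N. Shimkin. The $c\mu/\theta$ rule for many-server queues with abandonment. *Oper. Res.* 58 (2010).
2. R. Atar, W. Kang, H. Kaspi, K. Ramanan. Large-time limit of nonlinearly coupled measure-valued equations that model many-server queues with reneging. arXiv:2107.05226.
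3. R. Atar, H. Kaspi, N. Shimkin. Fluid limits for many-server systems with reneging under a priority policy. *Math. Oper. Res.* 39 (2014).
4. A. Aveklouris, L. DeValve, M. Stock, A. R. Ward. Matching impatient and heterogeneous demand and supply. arXiv:2102.02710.
5. G. Choquet, J. Deny. Sur l'équation de convolution $\mu=\mu*\sigma$. *C. R. Acad. Sci. Paris* 250 (1960).
6. D. J. Daley, D. Vere-Jones. *An Introduction to the Theory of Point Processes*, Vol. II, 2nd ed. Springer, 2008.
7. S. Foss, A. L. Stolyar. Large-scale join-idle-queue system with general service times. *J. Appl. Probab.* 54 (2017).
8. W. Kang, K. Ramanan. Fluid limits of many-server queues with reneging. *Ann. Appl. Probab.* 20 (2010).
9. W. Kang, K. Ramanan. Asymptotic approximations for stationary distributions of many-server queues with abandonment. *Ann. Appl. Probab.* 22 (2012).
10. X. Liu, K. Gong, L. Ying. Large-system insensitivity of zero-waiting load balancing algorithms. arXiv:2202.07971.
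11. Y. Liu, W. Whitt. Nearly periodic behavior in the overloaded G/D/s+GI queue. *Stoch. Syst.* 1 (2011).
12. Z. Long, J. Zhang. Convergence to equilibrium states for fluid models of many-server queues with abandonment. *Oper. Res. Lett.* 42 (2014). Preprint: arXiv:1308.5318.
13. P. Michel, S. Mischler, B. Perthame. General relative entropy inequality: an illustration on growth models. *J. Math. Pures Appl.* 84 (2005).
14. A. L. Puha, A. R. Ward. Scheduling an overloaded multiclass many-server queue with impatient customers. *INFORMS TutORials in Operations Research* (2019).
15. A. L. Stolyar. Pull-based load distribution in large-scale heterogeneous service systems. *Queueing Syst.* 80 (2015).
16. A. L. Stolyar, E. Yudovina. Tightness of invariant distributions of a large-scale flexible service system under a priority discipline. *Stoch. Syst.* 2 (2012).
17. A. R. Ward. Open problem—regarding static priority scheduling for many-server queues with reneging. *Stoch. Syst.* 9 (2019).
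18. J. Zhang. Fluid models of many-server queues with abandonment. *Queueing Syst.* 73 (2013).
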